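\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{fact}[thm]{Fact}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\erk}{\mathrm{erk}}
\newcommand{\pow}{\mathrm{pow}}
\newcommand{\dd}{\mathrm{d}}

\title{Entropy rank and products of free groups in $\Out(\F_n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this article, we show that the products $\F_2^k\times\Z^m$ that embed coarsely into $\Out(\F_n)$ or $\Aut(\F_n)$, $n\geq 3$, are exactly those that occur as subgroups. In particular, a product of $2n-3$ trivalent trees does not embed coarsely into $\Out(\F_n)$. It does not even admit a Lipschitz map to $\Out(\F_n)$ with fibres of subexponential growth. The obstruction is the \emph{entropy rank} of a group, the largest dimension of a stationary random flat with positive entropy in every direction. Our main result is that $\Out(\F_n)$ has entropy rank $2n-4$.
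\end{abstract}

\tableofcontents

\section{Introduction}

Can the products of free groups contained in a group be recognised from its large-scale geometry? Irreducible lattices in products of trees show that the answer is negative in general, but it has recently been found to be positive in several important families. Genevois \cite{Gen26} proved that a cocompact special group contains $\F_2\times\F_2$ as soon as it contains a quasi-isometrically embedded copy of it, and asked for a hierarchy of geometric properties detecting all the products $\F_2^k\times\Z^m$. Bader, Bensaid and Petyt \cite{BBP26} treated quasi-isometric embeddings of $\F_2^k$ into $k$-dimensional right-angled Artin groups. Hagen and Sisto \cite{HS26} obstructed coarse embeddings of $\F_2^k$ into hierarchically hyperbolic spaces, and deduced that $\F_2^k$ embeds coarsely into a mapping class group only when it is a subgroup.

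These results rest on a cubical or hierarchical description of the word metric. No such description exists for $\Out(\F_n)$, whose Dehn function is exponential when $n\geq3$ (see \cite{HM13}). We prove that the same rigidity nevertheless holds.

\begin{thm}\label{thm:Main}
Let $n\geq 3$, and let $(G,r)$ be either $(\Out(\F_n),2n-4)$ or $(\Aut(\F_n),2n-3)$. For all $k,m\geq0$, the following are equivalent:
\begin{itemize}
\item[(i)] $G$ contains $\F_2^k\times\Z^m$ as an undistorted subgroup;
\item[(ii)] $G$ contains $\F_2^k\times\Z^m$ as a subgroup;
\item[(iii)] $\F_2^k\times\Z^m$ embeds quasi-isometrically into $G$;
\item[(iv)] $\F_2^k\times\Z^m$ embeds coarsely into $G$;
\item[(v)] $k\leq r$ and $k+m\leq r+1$.
\end{itemize}
\end{thm}

For subgroups, the bound $k\leq r$ is a theorem of Horbez and Wade \cite{HW20}, and the extremal products were classified by Bridson and Wade \cite{BW}. For coarse embeddings, the bound $k+m\leq r+1$ follows from the virtual cohomological dimension \cite{CV86,Sau06}. What is new is that $\F_2^{r+1}$ is excluded, which to our knowledge was open even for quasi-isometric embeddings. The usual homological invariants do not see this: $\F_2^{r+1}$ and $G$ have the same dimension, and both have a non-zero $\ell^2$-Betti number in that dimension \cite{GN21}.

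Our obstruction applies to a much larger class of maps. Say that a map $\varphi$ has \emph{subexponential fibres} if $\sup_{p,g}|B(p,R)\cap\varphi^{-1}(g)|=e^{o(R)}$. This includes coarse embeddings, regular maps, and the $x^{\eta(y)}$-gentle maps of \cite{Gen26}.

\begin{thm}\label{thm:Gentle}
With $(G,r)$ as above, there is no Lipschitz map $\F_2^{r+1}\to G$ with subexponential fibres.
\end{thm}

\begin{cor}
Let $n\geq3$. A finitely generated group that embeds coarsely into $\Out(\F_n)$ contains no direct product of $2n-3$ non-amenable groups. No Bruhat--Tits building of dimension $2n-3$ embeds coarsely into $\Out(\F_n)$.
\end{cor}

\begin{proof}
The group $\F_2$ embeds quasi-isometrically into every finitely generated non-amenable group \cite{BS97}, and $\F_2^k$ into every Bruhat--Tits building of dimension $k$ \cite{BN24}.
\end{proof}

In order to prove these statements, we associate to a finitely generated group $G$ its \emph{entropy rank} $\erk(G)$. Loosely speaking, this is the largest $d$ for which there is a stationary random Lipschitz map $\Z^d\to G$ that produces information at a linear rate in every direction. A Lipschitz map $\F_2^k\to G$ with subexponential fibres forces $\erk(G)\geq k$. So our real goal is:

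\begin{thm}\label{thm:Rank}
For every $n\geq3$, we have $\erk(\Out(\F_n))=2n-4$ and $\erk(\Aut(\F_n))=2n-3$.
\end{thm}

The proof is an induction with two steps. The first one holds for arbitrary extensions, however distorted the kernel is.

\begin{thm}\label{thm:Ext}
Let $1\to F\to G\to Q\to1$ be an exact sequence of finitely generated groups with $F$ free of rank $\geq2$. Then $\erk(G)\leq\erk(Q)+1$.
\end{thm}

The second step, Theorem~\ref{thm:Reduction}, shows that a random flat of dimension $2n-3$ in $\Out(\F_n)$ with positive entropy in every direction must preserve a free factor of rank $n-1$. Reducing to stabilisers of free factors is the strategy of \cite{HW20} for subgroups and of \cite{GHL22} for cocycles of higher rank lattices. Here, we have neither commuting subgroups nor higher rank rigidity at our disposal. Instead, in the spirit of \cite{BKS16}, we regard the flat as a top-dimensional cycle in the spine of outer space. Folding paths can be prolonged inside such a cycle, and the trifurcation argument of Burton and Keane \cite{BK89} then prevents it from branching in Horbez's graph of cyclic splittings.

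Since we work in top dimension, our method does not answer the following question.

\begin{question}
Let $H$ be a finitely generated subgroup of $\Out(\F_n)$. If $\F_2^k$ embeds coarsely into $H$, is it a subgroup of $H$?
\end{question}

\paragraph{Conventions.} Word lengths and the $\ell^1$-norm of $\R^d$ are denoted by $|\cdot|$, and $B_R:=[-R,R]^d$. The letter $C$ stands for constants that may change from line to line.

\section{Stationary flats}\label{section:Flats}

In this section, we define the entropy rank of a finitely generated group $G$ and relate it to products of trees.

\begin{definition}
A \emph{(stationary) $d$-flat} in $G$ is the data of an ergodic measure-preserving action of $\Z^d$ on a standard probability space $\Omega$ and of a measurable family of maps $f_\omega:\Z^d\to G$ such that
$$f_\omega(v+w)=f_\omega(v)f_{v\omega}(w)\quad\text{and}\quad|f_\omega(v)|\leq C|v|$$
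for some constant $C$. An \emph{extension} of $f$ is its pull-back to an ergodic system that factors onto $\Omega$. An \emph{invariant} element of a $G$-space $X$ is a measurable map $x:\Omega\to X$ with $x(\omega)=f_\omega(v)x(v\omega)$.
\end{definition}

We usually omit $\omega$. A \emph{length function} is a symmetric subadditive map $\ell:G\to[0,\infty)$ with $\ell(1)=0$. Our first lemma is a form of the shape theorem of first passage percolation \cite{Boi90}.

\begin{lemma}\label{lem:Shape}
For every $d$-flat $f$ and every length function $\ell$, there is a seminorm $\|\cdot\|_\ell$ on $\R^d$ such that, almost surely,
$$\max_{v,w\in B_R\cap\Z^d}\big|\ell(f(v)^{-1}f(w))-\|w-v\|_\ell\big|=o(R).$$
Moreover, $\|v\|_\ell\leq\mathbb{E}\,\ell(f(v))$ for every $v\in\Z^d$.
\end{lemma}

\begin{proof}
By Kingman's theorem, $\ell(f_\omega(jv))/j$ converges. Replacing $\omega$ with $w\omega$ changes the numerator by $O(|w|)$, so the limit is a constant $\|v\|_\ell=\inf_j\mathbb{E}\,\ell(f(jv))/j$. It extends to a seminorm, and $\ell(f(v))=\|v\|_\ell+o(|v|)$ because $f$ is Lipschitz. Given $\epsilon>0$ and $t$ large, the set of $\omega$ for which this error is at most $\epsilon|v|+t$ for all $v$ has measure $>1-\epsilon^d$. By the ergodic theorem, for $R$ large every point of $B_R$ is $O(\epsilon R)$-close to some $v$ with $v\omega$ in this set. The uniform estimate follows.
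\end{proof}

\begin{definition}
A length function is \emph{admissible} if $|\{\ell\leq t\}|=O(e^t)$. The \emph{entropy} of a flat is the function $h:=\inf_\ell\|\cdot\|_\ell$, where $\ell$ ranges over the admissible length functions. The flat is \emph{non-degenerate} if $h$ is a norm. The \emph{entropy rank} $\erk(G)$ is the supremum of the dimensions of the non-degenerate flats in $G$.
\end{definition}

Passing to an extension does not change the entropy. If $\Sigma\ni1$ is a finite symmetric generating set, then $\ell_\Sigma:=\log|\Sigma|\cdot|\cdot|_\Sigma$ satisfies $|\{\ell_\Sigma\leq t\}|\leq e^t$. These countably many length functions suffice:

\begin{lemma}\label{lem:Seminorm}
The entropy $h$ is a seminorm, and for every $\epsilon>0$ there is some $\Sigma$ with $\|\cdot\|_{\ell_\Sigma}\leq h+\epsilon|\cdot|$. Moreover, $G$ contains non-degenerate flats of every dimension $\leq d-\dim\ker h$.
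\end{lemma}

\begin{proof}
Let $\ell_1,\dots,\ell_j$ be admissible and set $\Sigma:=\bigcup_i\{\ell_i\leq t\}$ with $t\to\infty$. Then $\log|\Sigma|\leq t+O(1)$, and $\Sigma$ contains the ball of radius $t/C$, so $\|\cdot\|_{\ell_\Sigma}\leq C|\cdot|$. Let $u\in\R^d$ satisfy $\|u\|_{\ell_i}+\epsilon|u|=1$, and let $v$ be a lattice point closest to $tu$. We always have $|f(v)|_\Sigma=O(1/\epsilon)$, and $f(v)\in\Sigma$ with probability tending to $1$, uniformly in $u$. Hence $\|v\|_{\ell_\Sigma}\leq(1+o(1))t$, and
$$\|\cdot\|_{\ell_\Sigma}\leq(1+o(1))\big(\min\nolimits_i\|\cdot\|_{\ell_i}+\epsilon|\cdot|\big).$$
Taking $j=2$ shows that $h$ is subadditive. Taking one fixed length function, together with nearly optimal ones for a fine net of the unit sphere, gives the approximation of $h$.

Finally, restrict $f$ to a coordinate sublattice whose span meets $\ker h$ trivially. On almost every ergodic component, the seminorms $\|\cdot\|_{\ell_\Sigma}$ are the restrictions of the original ones. So the same is true of the entropy.
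\end{proof}

Non-degeneracy will be used through the next lemma, which says that a flat escapes from small sets. It is essential that these sets are not random.

\begin{lemma}\label{lem:Escape}
Let $f$ be a non-degenerate flat, let $0\leq a<b$, and let $P_R\subset G$ be sets with $|P_R|\leq e^{aR}$ for all large integers $R$. Almost surely, for every $C$ and all large $R$,
$$v,w\in B_{CR}\ \text{ and }\ f(v)^{-1}f(w)\in P_R\quad\Longrightarrow\quad h(w-v)\leq bR.$$
In particular, if $P\subset G$ has subexponential growth, then $f^{-1}(P)$ is almost surely finite.
\end{lemma}

\begin{proof}
Fix $a<b'<b$. Give weight $b'R$ to the elements of $P_R^{\pm1}$ for $R\geq R_0$, and weight $R_0$ to the generators of $G$. If $R_0$ is large, then $\sum e^{-\text{weight}}<1$. So the weighted word length $\ell$ satisfies $\sum_ge^{-\ell(g)}<\infty$ and is admissible. Apply Lemma~\ref{lem:Shape} to $\ell$. For the last assertion, take $P_R:=\{g\in P\mid|g|\leq CR\}$ and $b$ small.
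\end{proof}

\begin{prop}\label{prop:Trees}
If there is a Lipschitz map $\varphi:\F_2^k\to G$ with subexponential fibres, then $\erk(G)\geq k$.
\end{prop}

\begin{proof}
Choose $k$ infinite positive words in the two generators by independent fair coin tosses. For $v\in\Z^k$, let $\xi(v)\in\F_2^k$ consist of their prefixes of lengths $\max(v_i,0)$. Choose $u$ uniformly in $\{0,\dots,N\}^k$ and consider
$$f(v):=\varphi(\xi(u))^{-1}\varphi(\xi(u+v)).$$
As $N\to\infty$, the law of $f$ subconverges, in the compact space of $C$-Lipschitz maps with $f(0)=1$, to a law that is invariant under the shifts $f\mapsto f(v)^{-1}f(v+\cdot)$.

Write $v=v^+-v^-$, where $v^\pm$ are non-negative with disjoint supports. Conditionally on $u$ and $\xi(u)$, the point $\xi(u+v)$ is uniformly distributed on $2^{|v^+|}$ points of a ball of radius $|v|$. So, in the limit, $\mathbb{P}(f(v)=g)\leq2^{-|v^+|+o(|v|)}$ for every $g$. By stationarity, the same holds with $v^-$. Therefore,
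$$\mathbb{P}\big(\ell_\Sigma(f(v))\leq|v|/4\big)\leq e^{|v|/4}\,2^{-|v|/2+o(|v|)},$$
which is summable. By the Borel--Cantelli lemma and Lemma~\ref{lem:Seminorm}, almost every ergodic component has entropy at least $|\cdot|/4$.
\end{proof}

\section{Extensions with free kernels}\label{section:Ext}

This section is devoted to Theorem~\ref{thm:Ext} and to the base case of our induction. The difficulty is that an element of $F$ of length $R$ in $G$ may be an exponentially long word. We exploit the fact that such a word has few subwords and no large powers.

Fix a basis of $F$, with Cayley tree $T$. For a reduced word $w$, let $\pow(w)$ be the largest $j$ such that $w$ has a non-empty subword of the form $u^j$. The first assertion below is due to Alibegovi\'c \cite{Ali02}.

\begin{fact}\label{fact:Power}
We have $\pow(\phi(w))\leq\pow(w)+C|\phi|$ for all $w\in F$ and $\phi\in\Aut(F)$. A word of length $t\geq1$ has $O(\pow(w))$ occurrences in any subword of $w$ of length $O(t)$.
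\end{fact}

\begin{proof}
Let $\theta$ be a generator of $\Aut(F)$. If $\theta(w)$ contains $u^j$, then, by bounded cancellation, $w$ contains the $(j-C)$th power of the cyclic reduction of $\theta^{-1}(u)$. For the second assertion, two occurrences at distance $p\leq t$ produce a power of exponent at least $t/p$.
\end{proof}

Given a finite set $E\subset F$, a \emph{piece} is a point of $E$ or a component of $T\setminus E$. There are $O(|E|)$ pieces, and we denote by $[p]$ the piece containing $p$. An element of $F$ is \emph{$R$-short} if the corresponding inner automorphism has length $\leq R$ in $\Aut(F)$.

\begin{lemma}\label{lem:Pieces}
Let $X$ be a non-empty set of $R$-short elements and $E\subset F$ a finite set containing $1$. There is a set $\mathcal{P}$ of $O(R^3|X||E|)$ pairs of pieces with the following property. If $w$ is $R$-short and is a product of at most $R$ elements of $X^{\pm1}$, then $([p],[pw])\in\mathcal{P}$ for all but $O(R^3|E|)$ elements $p\in F$.
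\end{lemma}

\begin{proof}
An $R$-short element $x$ is a subword of $xax^{-1}=\theta_1\cdots\theta_j(a)$ for some letter $a$ and some $j=O(R)$ Nielsen generators $\theta_i$. So it has length $e^{O(R)}$, and $\pow(x)=O(R)$.

\begin{claim}\label{claim:Extend}
A word $u$ of length $t\geq1$ is the middle part of only $O(R^2|X|)$ subwords of length $19t$ of elements of $X^{\pm1}$.
\end{claim}

Fix $x\in X^{\pm1}$ and consider the $O(R)$ words $\theta_1\cdots\theta_i(a')$, where $0\leq i\leq j$ and $a'$ is a letter or its inverse. Each one is a letter, an earlier word, or the reduced product of two earlier words. As usual for straight-line programs, a subword of $x$ of length $\geq2$ first appears in this list across the junction of such a product. By Fact~\ref{fact:Power}, $u$ has $O(R)$ occurrences within $19t$ of each junction. This proves the claim.

\medskip
Let $H$ be the convex hull of $E$, rooted at $1$. Its \emph{nodes} are its branch points and the points of $E$; there are at most $2|E|$ of them. If $[p,pw]$ misses $E$, then $[p]=[pw]$, and we put all the diagonal pairs in $\mathcal{P}$. Otherwise, write $[p,pw]\cap H=[a,b]$. The pair $(a,b)$ determines $([p],[pw])$ up to $O(1)$ choices, so it suffices to count pairs $(a,b)$. There are $O(|E|)$ of them with $\dd(a,b)<4$.

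For the others, let $t$ be the power of $2$ with $4t\leq\dd(a,b)<8t$. There are $O(R)$ possible values of $t$. The distance to the root is monotone along at least half of $[a,b]$. So $[a,b]$ contains a monotone segment $I$ of length $t$ whose endpoints have depths divisible by $t$. It is determined by its deeper endpoint, which is joined to a node by a path in $H$ of length $<8t$ with no node in its interior. Such a path is monotone. Hence, for each $t$, the segment $I$ belongs to a family of $O(|E|)$ segments that depends neither on $p$ nor on $w$.

The reduced word $w$ is a concatenation of at most $R$ subwords of elements of $X^{\pm1}$. Call their endpoints the \emph{breaks} of $w$. If $I$ lies within $9t$ of a break along $[p,pw]$, then $p$ is determined by $t$, by the oriented segment $I$, by the break, and by one of the $O(R)$ occurrences of the label of $I$ near this break. This accounts for $O(R^3|E|)$ exceptional elements $p$.

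Otherwise, prolong $I$ by $9t$ on both sides along $[p,pw]$, to a segment $J$. By Claim~\ref{claim:Extend}, $I$ determines $J$ up to $O(R^2|X|)$ choices, independently of $w$. Since $[a,b]=J\cap H$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Ext}]
Let $f$ be a non-degenerate flat in $G$, with entropy $h$, and let $\bar f$ be its image in $Q$. By Lemma~\ref{lem:Seminorm}, it suffices to show that the entropy of $\bar f$ cannot vanish on a plane $\Pi$. Assume that it does. We will walk along a half-circle in $\Pi$ and find that its two ends share too much information.

Choose $u_0,\dots,u_k\in\Pi$ with $h(u_i)=1$, $u_k=-u_0$, and $h(u_{i+1}-u_i)\leq1/10$. Set $\delta:=1/(100k)$. By Lemma~\ref{lem:Seminorm}, there are length functions $\ell$ on $G$ and $\bar\ell$ on $Q$, both of the form $\ell_\Sigma$, with $\|\cdot\|_\ell\leq(1+\delta/2)h$ and $\|\cdot\|_{\bar\ell}\leq\delta h/2$ on $\Pi$. Below, all the sets are non-random, and the assertions about $f$ hold almost surely for $R$ large.

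Lift each $q\in Q$ to some $\hat q\in G$ with $|\hat q|=O(|q|)$, and set $p(g):=g\,\hat{\bar g}^{-1}\in F$. Then $p(g)^{-1}p(gg')$ only depends on $\bar g$ and $g'$. Let $v_i$ be a lattice point closest to $Ru_i$ and set $p_i:=p(f(v_i))$. By Lemma~\ref{lem:Shape}:
\begin{itemize}
\item along lattice paths following the chords $[v_i,v_{i+1}]$, the map $\bar f$ takes values in $Q_R:=\{q\mid|q|\leq CR,\ \bar\ell(q)\leq\delta R\}$, a set of size $\leq e^{\delta R}$;
\item each $p_i$ belongs to $P:=\{p(g)\mid\ell(g)\leq(1+\delta)R\}$, a set of size $\leq e^{(1+\delta)R}$;
\item each $w_i:=p_i^{-1}p_{i+1}$ belongs to a set of size $\leq e^{(1/5+\delta)R}$.
\end{itemize}
Moreover, $w_i$ is $O(R)$-short. Following the lattice path, we see that it is a product of $O(R)$ elements of a set $X$ of $O(e^{\delta R})$ elements, all $O(R)$-short.

Call a subset of $F$ \emph{negligible} if it has size $\leq e^{(1-2\delta)R}$. Since $p_i$ determines $f(v_i)$ up to $|Q_R|$ choices, Lemma~\ref{lem:Escape} shows that $p_i$ avoids any given sequence of negligible sets.

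Choose $E\ni1$ of size $\leq e^{R/2}+1$ such that every piece contains at most $e^{(1/2+\delta)R}$ points of $P$. (Repeatedly cut the tree at a deepest vertex that still has more descendants in $P$ than this.) Lemma~\ref{lem:Pieces} provides a set $\mathcal{P}$ of size $\leq e^{(1/2+2\delta)R}$. The union of the exceptional sets, over all the possible values of $w_i$, is negligible. Hence $([p_i],[p_{i+1}])\in\mathcal{P}$. At most $e^{(1/2-3\delta)R}$ pieces are the first entry of more than $e^{5\delta R}$ pairs of $\mathcal{P}$, and they meet $P$ in a negligible set. So $[p_i]$ determines $[p_{i+1}]$ up to $e^{5\delta R}$ choices.

It follows that $(p_0,p_k)$ lies in a set of size at most $e^{(1+\delta)R}e^{5k\delta R}e^{(1/2+\delta)R}$. Thus, $f(v_0)^{-1}f(v_k)$ lies in a set of size at most $e^{(3/2+(5k+4)\delta)R}\leq e^{1.6R}$. But $h(v_k-v_0)=2R+O(1)$, which contradicts Lemma~\ref{lem:Escape}.
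\end{proof}

For $\Aut(\F_2)$, Theorem~\ref{thm:Ext} is not sharp, and we use surfaces. The count below is of the same kind as those in \cite{Gen26,HS26}.

\begin{prop}\label{prop:Base}
We have $\erk(\Aut(\F_2))\leq1$.
\end{prop}

\begin{proof}
The group $\Aut(\F_2)$ has finite index in the extended mapping class group of the twice-punctured torus, whose pants graph is hyperbolic \cite{BF06}. Let $\ell(g)$ be the displacement of a fixed vertex of this graph, and let $f$ be a non-degenerate $2$-flat. By Lemma~\ref{lem:Shape}, the seminorm $\|\cdot\|_\ell$ is $0$-hyperbolic, so it vanishes on some $u\neq0$. Given $\epsilon>0$ and $R$ large, $f$ therefore sends a lattice point closest to $Ru$ into $P_R:=\{g\mid|g|\leq CR,\ \ell(g)\leq\epsilon R\}$.

Fix a marking $\mu$. For $g\in P_R$, a resolution of a hierarchy from $\mu$ to $g\mu$ is a path with $O(R)$ bounded steps in the marking graph, along which the pants decomposition changes $O(\epsilon R)$ times \cite[Theorem~6.10 and Section~8]{MM00}. Only $O(t^2)$ markings within distance $t$ of a given one have the same pants decomposition. Choosing the times of the changes, and then the markings at these times, we get $|P_R|\leq(C/\epsilon)^{C\epsilon R}$. For $\epsilon$ small, this contradicts Lemma~\ref{lem:Escape}.
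\end{proof}

\section{Coarse stabilisers of cyclic splittings}\label{section:Splittings}

From now on, $F:=\F_n$ with $n\geq3$. In this section, $A$ is a free factor of $F$ of rank at most $n-2$, possibly trivial. Our goal is Proposition~\ref{prop:Acyl}, a weak form of acylindricity for a hyperbolic graph associated to $A$.

\subsection{Preliminaries}

An element of $F$ is \emph{peripheral} if it is conjugate into $A$. A \emph{very small tree} is a non-trivial minimal action of $F$ on an $\R$-tree in which $A$ is elliptic, tripod stabilisers are trivial, and non-trivial arc stabilisers are maximal cyclic and non-peripheral. It is a \emph{Grushko tree} if it is simplicial, with trivial edge stabilisers and only peripheral elliptic elements. The space of projective classes of very small trees is compact. A very small tree either collapses onto a one-edge splitting, or has dense orbits and trivial arc stabilisers \cite{Hor17}.

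Two trees are \emph{compatible} if some tree maps onto both by equivariant alignment-preserving maps. Equivalently, the sum of their translation length functions is the length function of a tree, which is a closed condition \cite[Theorem~A.10]{GL17}.

Let $Z$ be the graph whose vertices are the very small one-edge splittings, two of them being adjacent when they are compatible. This is the graph $FZ^{max}$ of \cite{Hor16}. For convenience, we add one vertex for each simplicial type of Grushko tree and join it to its one-edge collapses. This does not change the quasi-isometry type. For a very small tree $T$, let $\mathcal{R}(T)\subset Z$ be the set of one-edge splittings that are compatible with some very small tree compatible with $T$. A \emph{relative free factor} is a non-peripheral vertex group of a non-trivial free splitting in which $A$ is elliptic.

We will use the following results. Of \emph{arational} trees, we only need the last two items.

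\begin{thm}\label{thm:Known}
\leavevmode
\begin{itemize}
\item[(a)] The graph $Z$ is hyperbolic. Folding paths between Grushko trees, guided by morphisms with at least two gates at every point, are uniformly Hausdorff close to geodesics \cite[Section~2]{Hor16}.
\item[(b)] If $T$ is joined to a simplicial tree by a finite chain of successively compatible very small trees, then $\mathcal{R}(T)$ is non-empty and has uniformly bounded diameter \cite[Section~4 and Theorem~6.2]{Hor16}.
\item[(c)] A sequence of Grushko trees that converges projectively to an arational tree is unbounded in $Z$ \cite{GH22,Hor16}.
\item[(d)] There is a Borel map, equivariant under the stabiliser of $[A]$, that associates to every non-arational projective very small tree a non-empty finite set of conjugacy classes of relative free factors \cite{Rey12,Hor14,GHL22}.
\end{itemize}
\end{thm}

\begin{lemma}\label{lem:Chain}
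Two vertices of $Z$ that are joined by a chain of $j$ successively compatible very small trees lie at distance $O(j)$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:Known}(b), it suffices to show that $\mathcal{R}(T)\cap\mathcal{R}(T')\neq\emptyset$ for consecutive trees of the chain. If one of them collapses onto a one-edge splitting, this splitting lies in both sets. Otherwise, $T$ and $T'$ have trivial arc stabilisers, and so does their common refinement $T+T'$. It is therefore very small, and $\emptyset\neq\mathcal{R}(T+T')\subset\mathcal{R}(T)\cap\mathcal{R}(T')$.
\end{proof}

\subsection{Polynomial growth}

Let $\mathcal{N}\leq\Out(F)$ be the group of the classes that have a representative restricting to the identity on $A$. Because of Dehn twists about peripheral elements, we cannot expect coarse stabilisers in $\mathcal{N}$ to be finite.

\begin{prop}\label{prop:Acyl}
For every $c$, there is some $D$ such that, for all Grushko trees $x,y\in Z$ with $\dd(x,y)\geq D$, the set
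$$P:=\{g\in\mathcal{N}\mid\dd(x,gx)\leq c,\ \dd(y,gy)\leq c\}$$
has polynomial growth in $\Out(F)$.
\end{prop}

\begin{proof}
Let $T_0$ be the Cayley tree of $F$. For $j\geq1$, add an edge between any two vertices that lie on the axis of a conjugate of a non-trivial element of $A$ of length $\leq j$. Let $\dd_j$ be the resulting $F$-invariant metric. If $p'\in[p,p'']$ in $T_0$, then some edge of any path from $p$ to $p''$ spans a segment of $T_0$ containing $p'$. Hence
\begin{equation}\label{eq:Additive}
\dd_j(p,p')+\dd_j(p',p'')\leq\dd_j(p,p'')+1.
\end{equation}
In particular, the $\dd_j$ are uniformly hyperbolic. If $\phi$ represents $g^{-1}$, set $\lambda_j(g):=\min_p\max_a\dd_j(p,\phi(a)p)$, where $a$ ranges over the basis.

Assume first that some $\lambda_j$ is bounded on $P$. For $g\in P$ and $|w|\leq2$, the cyclic reduction of $\phi(w)$ is then a concatenation of boundedly many letters and subwords of periodic words with period $\leq j$. By Fact~\ref{fact:Power}, these subwords have length $O(|g|)$. So there are polynomially many possibilities, in terms of $|g|$, for the conjugacy classes of the $\phi(w)$. These classes determine $g$ up to boundedly many choices, and we are done.

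Otherwise, choose $g_j\in P$ with $\lambda_j:=\lambda_j(g_j)\geq j$, and representatives $\phi_j$ of $g_j^{-1}$. We will bound $\dd(x,y)$ in terms of $c$. Let $F$ act on $(F,\dd_j/\lambda_j)$ through $\phi_j$. The ultralimit, based at points realising the minimum, is an action on an $\R$-tree with no global fixed point. Let $T$ be its minimal subtree.

\begin{claim}
The tree $T$ is very small.
\end{claim}

For $a\in A$, the element $\phi_j(a)$ is conjugate to $a$. So $a$ is elliptic in $T$, and so is $A$, being finitely generated. Let $w\neq1$ fix a non-degenerate arc, the limit of $[p_j,p_j']$. By \eqref{eq:Additive}, $p_j$ and $p_j'$ are at $\dd_j$-distance $o(\lambda_j)$ from the axis of $\phi_j(w)$ in $T_0$, and a period of this axis has $\dd_j$-diameter $o(\lambda_j)$. It follows that the roots of $w$ fix the arc, and that $w$ fixes no tripod. Also, $w$ is not peripheral, since otherwise the axis would eventually have diameter $1$. Finally, if $w'\neq1$ fixes the same arc, then the axes of $\phi_j(w)$ and $\phi_j(w')$ overlap along arbitrarily many periods of both, so $w$ and $w'$ commute. The claim is proved.

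\begin{claim}
The projective ultralimit $U$ of $g_jx$ is compatible with $T$, and so is that of $g_jy$.
\end{claim}

Let $S$ be a free cocompact simplicial $F$-tree that collapses onto $x$. Pull the metric of $x$ back to a pseudo-metric $\dd_x$ on $S$, and pull $\dd_j$ back by a fixed equivariant quasi-isometry $S\to F$. Along the geodesics of $S$, the former is additive. The latter is additive up to a constant independent of $j$, by \eqref{eq:Additive} and bounded cancellation. Choose $\mu_j$ such that $g_jx/\mu_j\to U$. Then $\dd_j/\lambda_j+\dd_x/\mu_j$ is additive up to $o(1)$, hence $o(1)$-hyperbolic. Its stable translation lengths, for the action through $\phi_j$, converge to the sum of those of $T$ and $U$. Its minimal displacements are bounded, since otherwise a further rescaling would produce an action of $F$ on an $\R$-tree by elliptic isometries with no global fixed point. So the ultralimit is a tree whose length function is this sum. The same argument applies to $y$, which proves the claim.

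\medskip
We conclude as in Kobayashi's argument for the unboundedness of the curve graph. The ultralimit of paths of length $\leq c$ from $x$ to $g_jx$ is a chain of compatible very small trees from $x$ to $U$, and similarly for $y$. So $x$ and $y$ are joined, through $T$, by a chain of at most $2c+3$ trees. Lemma~\ref{lem:Chain} bounds $\dd(x,y)$.
\end{proof}

\section{Cycles in outer space}\label{section:Spine}

In this section, we record how cycles can be filled in some subcomplexes of the spine of outer space. All our chains have coefficients in $\Z/2\Z$, so they can be regarded as sets of simplices.

The \emph{spine} $K$ is the realisation of the poset of free minimal simplicial $F$-trees with no vertex of degree two, where $S>S'$ if $S$ collapses onto $S'$. It is contractible of dimension $d:=2n-3$, and $\Out(F)$ acts on it properly and cocompactly \cite{CV86}. Its vertices index the open simplices of outer space. If a set $U$ of vertices is \emph{upper}, i.e.\ stable under passing to larger elements, then the union $\mathrm{cv}(U)$ of its open simplices deformation retracts onto the subcomplex of $K$ spanned by $U$.

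Let $S_A$ denote the minimal subtree of a non-trivial free factor $A$ in $S$. Given a free factor system $\mathcal{A}$, let $K_\mathcal{A}$ be spanned by the trees $S$ such that the graphs $S_A/A$, for $[A]\in\mathcal{A}$, embed disjointly into $S/F$. This is an upper set, and $K_\emptyset=K$. If $\mathcal{A}$ has two components or more, then $K_\mathcal{A}$ contains no rose, so $\dim K_\mathcal{A}<d$.

Now let $A$ be a single free factor of rank $s\leq n-2$, with the convention that $K_A=K$ if $s=0$. The stabiliser of $[A]$ acts cocompactly on $K_A$, and there are two natural equivariant maps.
\begin{itemize}
\item Collapsing the translates of $S_A$ gives a Grushko tree $\pi(S)\in Z$. The map $\pi$ is Lipschitz for the path metric of $K_A$.
\item The \emph{core} $\kappa(S):=S_A$ defines an order-preserving map from $K_A$ to the spine $K(A)$ of $A$. If $s\leq1$, we take $K(A)$ to be a point.
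\end{itemize}
For a maximal vertex $q$ of $K(A)$, the set $\kappa^{-1}(q)$ is upper. Let $K_q$ be the subcomplex it spans. When $s\geq2$, its graphs have between $2s-2$ and $2n-2$ vertices. So, in all cases, the dimension of $K_q$ is at most
$$e:=d-\dim K(A)\geq3.$$

Give length one to the edges of our trees, and let $\Lambda(S,S')$ be the smallest $L$ such that translation lengths in $S$ and $S'$ differ by a factor at most $L$. Then $\log\Lambda(S,S')=O(\dd_K(S,S'))$. A chain has \emph{complexity $\leq L$ at $o$} if it has at most $L$ simplices and if all its vertices $S$ satisfy $\Lambda(o,S)\leq L$.

\begin{prop}\label{prop:Fill}
There is a constant $C$ such that the following hold.
\begin{itemize}
\item[(i)] The complex $K_\mathcal{A}$ is contractible. For every vertex $o\in K_\mathcal{A}$ and every $L\geq2$, each reduced cycle in $K_\mathcal{A}$ of complexity $\leq L$ at $o$ bounds a chain in $K_\mathcal{A}$ of complexity $\leq L^C$ at $o$.
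\item[(ii)] Each $K_q$ is contractible. There is a vertex $\ast\in Z$ such that, for every $q$, every finite $e$-chain $y$ in $K_q$, and every vertex $S$ of $y$, the point $\pi(S)$ lies within $C$ of a geodesic $[\ast,\pi(S')]$ for some vertex $S'$ of $\partial y$.
\end{itemize}
\end{prop}

For $\mathcal{A}=\emptyset$, the first item is a version of the exponential isoperimetric inequalities of Hatcher and Vogtmann \cite{HV96}.

\begin{proof}
We use Skora's contraction of outer space, in the form given in \cite[Section~3]{GL07}: a morphism $T\to T'$ between free simplicial metric trees factors canonically through a path of such trees $T_t$, which depends continuously on $t$ and on the morphism.

For each orbit of vertices $p$ of $o$, choose three points of $\partial F$ with median $p$. If $p$ lies in a translate of some $o_A$ with $[A]\in\mathcal{A}$, choose two of them in the boundary of this translate. Given a metric tree $S\in\mathrm{cv}(K_\mathcal{A})$, send $p$ to the median of these points in $S$, and extend equivariantly and linearly on edges. Pulling back the metric yields a tree $o(S)$ in the closed simplex of $o$ and a morphism $o(S)\to S$, both continuous in $S$. Follow Skora's path backwards from $S$ to $o(S)$, passing to minimal subtrees, and then the straight segment from $o(S)$ to $o$.

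Each $o_A$ is mapped into $S_A$, so the images of the various translates of these subtrees are disjoint in every intermediate tree. We have therefore contracted $\mathrm{cv}(K_\mathcal{A})$. Moreover, a cycle bounds in the subcomplex spanned by the smallest upper set containing all the open simplices met by the tracks of its points.

To prove (i), it remains to examine the trees $T$ met by the tracks of the open simplex of a vertex $S$ with $\Lambda(o,S)\leq L$. There is an $O(L)$-Lipschitz equivariant map $o\to S$. By bounded cancellation, it sends $p$ within $O(L)$ of our median. So each edge of $o$ is mapped to a reduced path of $O(L)$ edges, which does not depend on the metric of $S$. Subdivide $T/F$ at its branch points and at the images of the vertices of $o$. This gives boundedly many arcs. Each arc is crossed by the image of an edge of $o$, so it is mapped to a subpath of one of our reduced paths. Hence there are $L^{O(1)}$ possibilities for the homotopy equivalence $T/F\to S/F$, and thus for the simplex of $T$. Furthermore, an edge of $o$ crosses $O(L)$ arcs, and an arc crosses $O(L)$ edges of $S$. So $\Lambda(o,T)=O(L^2)$, and (i) follows.

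For (ii), write $F=A\ast\langle t_1,\dots,t_{n-s}\rangle$ and let $\ast$ be the corresponding Grushko rose. If $s\geq2$, let $o/F$ be obtained by attaching the petals $t_i$ at a vertex of $q/A$, and choose all three boundary points in $\partial A$ for the vertices of $o_A$. If $s\leq1$, let $o/F$ be the rose, and choose two of the boundary points to be the ends of the axis of one petal, namely $A$ if $s=1$. For $S\in\mathrm{cv}(K_q)$, the morphism $o(S)\to S$ is then isometric on $o_A$, or on this axis. So it has two gates everywhere, and the contraction stays in $\mathrm{cv}(K_q)$.

In each intermediate tree $T$, collapse the components of the preimages of the translates of $S_A$. The result is a collapse of $\pi(T)$. These trees form a folding path from $\ast$ to $\pi(S)$, whose guiding morphism is injective on edges and still has two gates at each vertex. By Theorem~\ref{thm:Known}(a), $\pi(T)$ is uniformly close to $[\ast,\pi(S)]$. Thus, $\partial y$ bounds an $e$-chain whose vertices have the required property. This chain is $y$, because a contractible complex of dimension $\leq e$ has no non-zero finite $e$-cycle.
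\end{proof}

\section{Application to automorphisms of free groups}

We keep the notation $d=2n-3$. Most of this section is dedicated to the following statement, from which we deduce our main results in Section~\ref{section:End}.

\begin{thm}\label{thm:Reduction}
Every non-degenerate $d$-flat $f$ in $\Out(F)$ has an extension with an invariant conjugacy class of free factors of rank $n-1$.
\end{thm}

\subsection{The cycle of a flat}

Fix a vertex $S_0\in K$, and denote by $v_Q$ the least corner of a cube $Q$ in the standard cubulation of $\R^d$. By induction on dimension, extend $v\mapsto f(v)S_0$ to a chain map $f_\ast$ such that $f(v_Q)^{-1}f_\ast(Q)$ only depends on the tuple $(f(v_Q)^{-1}f(v))_{v\in Q}$. There are finitely many such tuples, so $f_\ast(Q)$ stays uniformly close to $f(v_Q)S_0$.

A multiple of the word length is admissible, so Lemma~\ref{lem:Shape} gives, almost surely,
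\begin{equation}\label{eq:QI}
|v-w|\leq C\,\dd_K(f(v)S_0,f(w)S_0)+o(R)\quad\text{for all }v,w\in B_R.
\end{equation}
In particular, $f$ is proper. So the sum $z:=\sum f_\ast(Q)$ over all the $d$-cubes is an invariant locally finite $d$-cycle in $K$.

\begin{lemma}\label{lem:NonZero}
Almost surely, $z\neq0$.
\end{lemma}

\begin{proof}
Define $\psi:K\to\R^d$ by $\psi_i(S):=\min_{v\in B_R}(v_i+C\,\dd_K(S,f(v)S_0))$ on vertices, and extend affinely. This map is uniformly Lipschitz, and \eqref{eq:QI} shows that $\psi f_\ast(Q)$ lies within $o(R)$ of $Q$ for every cube $Q\subset B_R$. So $\psi f_\ast(\partial B_R)$ is homologous to $\partial B_R$ in $\R^d\setminus\{0\}$. Hence the image of some simplex of $f_\ast(B_R)$ contains $0$. This simplex lies within $o(R)$ of $S_0$, so it does not occur in $f_\ast(Q)$ for any $Q\not\subset B_R$. It therefore belongs to $z$.
\end{proof}

An invariant free factor system is only a measurable object, and $f(v)S_0$ could a priori go arbitrarily far from $K_\mathcal{A}$. Our next lemma shows that the cycle cannot.

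\begin{lemma}\label{lem:Support}
If $\mathcal{A}$ is an invariant free factor system, then $z\subset K_\mathcal{A}$ almost surely. In particular, $\mathcal{A}$ has at most one component.
\end{lemma}

\begin{proof}
By ergodicity, $\mathcal{A}$ lies in the orbit of a fixed system $\mathcal{A}_0$. Fix a vertex $S_1\in K_{\mathcal{A}_0}$ and $\epsilon>0$. The distance from $f(v)$ to the coset $\{g\mid g\mathcal{A}_0=\mathcal{A}\}$ is a stationary Lipschitz function of $v$. By the ergodic theorem, its maximum on $B_R$ is $o(R)$. So, for $R$ large and $v\in\partial B_R$, we can choose $f'(v)$ in this coset within $\epsilon R$ of $f(v)$.

Using Proposition~\ref{prop:Fill}(i) inductively, for $\mathcal{A}$ and for $\emptyset$, extend $v\mapsto f'(v)S_1$ to a chain map $f'_\ast$ from $\partial B_R$ to $K_\mathcal{A}$, and construct a chain homotopy $\Theta$ from $f_\ast$ to $f'_\ast$ in $K$. We make the choices once and for all, so that $f(v_Q)^{-1}\Theta(Q)$ only depends on the tuple
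$$\big(f(v_Q)^{-1}f(v),\ f(v_Q)^{-1}f'(v)\big)_{v\in Q}.$$
There are at most $e^{C\epsilon R}$ such tuples, and each gives a chain with at most $e^{C\epsilon R}$ simplices, where $C$ does not depend on $\epsilon$.

Consequently, if a given $d$-simplex $c$ of $K$ occurs in $\Theta(Q)$, then $f(v_Q)$ lies in a non-random set of size $\leq e^{C\epsilon R}$. Since $|v_Q|\geq R$, Lemma~\ref{lem:Escape} rules this out when $\epsilon$ is small and $R$ is large. Thus, almost surely, each simplex $c$ of $z$ occurs in $f_\ast(B_R)+\Theta(\partial B_R)$ for $R$ large. The boundary of this chain is $f'_\ast(\partial B_R)$, which bounds in $K_\mathcal{A}$. As $K$ has no non-zero finite $d$-cycle, the chain lies in $K_\mathcal{A}$, and so does $c$. The last assertion follows from Lemma~\ref{lem:NonZero}.
\end{proof}

\subsection{Bounded projections}

Let $[A]$ be an invariant conjugacy class of free factors of rank $s\leq n-2$, possibly trivial. We slice $z\subset K_A$ over $K(A)$. For each top-dimensional simplex $\sigma=(q_0>\dots>q_{d-e})$ of $K(A)$, set
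$$y_\sigma:=\sum\,(T_0>\dots>T_e),$$
where the sum ranges over the simplices $(T_0>\dots>T_d)$ of $z$ with $\kappa(T_{e+i})=q_i$ for all $i$. This is the cap product of $z$ with the pull-back of the cocycle dual to $\sigma$. So it is a locally finite $e$-cycle in $K_{q_0}$. If $s\leq1$, the only slice is $z$.

\begin{lemma}
Almost surely, some $y_\sigma$ is non-zero.
\end{lemma}

\begin{proof}
Assume that $s\geq2$. A simplex of $z$ is a trivalent marked graph together with an ordering of the edges of a maximal tree, to be collapsed one at a time. For $0<i<d$, the face omitting $T_i$ lies in exactly two $d$-simplices. So $z$ also contains the simplices given by all the other orderings. Since the final rose lies in $K_A$, our maximal tree meets the core in a maximal tree of the core. Hence it contains exactly $2s-3$ entire edges of the trivalent graph $q_0/A$, each of which may be subdivided. Choose one edge in each of them, and collapse these edges last. The resulting simplex contributes to some $y_\sigma$. No other simplex cancels it: the $2s-2$ vertices of $T_e/F$ are the branch points of its core, so $T_e$ and $\sigma$ determine $T_{e+1},\dots,T_d$.
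\end{proof}

Let $Y_\sigma$ be the vertex set of $y_\sigma$, and $Y:=\bigsqcup_\sigma Y_\sigma$. Each $Y_\sigma$ is empty or infinite.

\begin{prop}\label{prop:Bounded}
Almost surely, $\pi(Y)$ is bounded in $Z$.
\end{prop}

\begin{proof}
Define the \emph{position} of $S\in Y$ as the lexicographically first $v$ that minimises $\dd_K(S,f(v)S_0)$. This distance is uniformly bounded, and boundedly many elements of $Y$ have a given position. Positions allow us to select, equivariantly, one element in each non-empty finite subset of $Y$. They also give the \emph{mass transport principle}: a measurable equivariant map from a subset of $Y$ to $Y$ is almost surely finite-to-one. Indeed, by stationarity, the expected number of arrows arriving at position $0$ equals the expected number of arrows leaving it.

We compute Gromov products of elements of $Y$ in $Z$, through $\pi$. Fix $\delta$ larger than the hyperbolicity constant of $Z$, the Lipschitz constant of $\pi$, and the constant of Proposition~\ref{prop:Fill}. Let $c$ be a large multiple of $\delta$.

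\begin{claim}\label{claim:Finite}
There is some $D$ such that the following holds almost surely. For all $M$, $q$, and $x,y\in Z$ with $\dd(x,y)\geq D$, there are only finitely many pairs $S,S'\in Y$ such that $\kappa(S)=q$, $\dd_{K_A}(S,S')\leq M$, and a geodesic $[\pi(S),\pi(S')]$ passes within $2c$ of both $x$ and $y$.
\end{claim}

The group $\mathcal{N}$ has finite index in the stabiliser of $q$. So the pairs of vertices of $K_A$ that satisfy the first two conditions fall into finitely many $\mathcal{N}$-orbits. Fix a representative $(S,S')$ and a finite set of Grushko trees that is uniformly dense along $[\pi(S),\pi(S')]$. If $(gS,gS')$ satisfies the third condition, then $gx'$ and $gy'$ are uniformly close to $x$ and $y$ for some $x',y'$ in this set. For $D$ large, Proposition~\ref{prop:Acyl} shows that the elements $g\in\mathcal{N}$ corresponding to given $x',y'$ lie in a translate of a set of polynomial growth.

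Hence all our vertices $S$ lie in a subset of $K$ of polynomial growth, which only depends on $A,M,q,x,y$. There are countably many such data. By Lemma~\ref{lem:Escape}, only finitely many positions occur, and the claim follows.

\medskip
Fix an integer $L$ much larger than $D$ and $c$. A \emph{tripod} is a triple in $Y$ whose three Gromov products $(S_i|S_j)_{S_k}$ are at least $10L$.

\begin{claim}\label{claim:Tripod}
Almost surely, there is no tripod.
\end{claim}

Assume the contrary. Choose $M$ such that, with positive probability, some tripod has diameter $\leq M$ in $K_A$ and positions pairwise within $M$. From now on, we only consider such tripods. Two of them \emph{overlap} if they have a core in common and if a geodesic side of one and a geodesic side of the other contain subsegments of length $2D$ at Hausdorff distance $\leq c$. By Claim~\ref{claim:Finite}, each tripod overlaps finitely many others. By the ergodic theorem, there are $N$ and $\alpha>0$ such that, for $R$ large, at least $\alpha R^d$ tripods are positioned in $B_R$ and overlap at most $N$ tripods each. Let $\mathcal{T}$ be the set of these.

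Let $\partial$ be the set of the elements of $Y$ that are positioned outside $B_R$ but adjacent, in their slice, to an element positioned inside. Then $|\partial|=o(R^d)$, because the density of the elements with a neighbour positioned more than $t$ away tends to $0$ as $t\to\infty$. Apply Proposition~\ref{prop:Fill}(ii) to the sum of the simplices of $y_\sigma$ that have a vertex positioned in $B_R$. It shows that, for every $S\in Y$ positioned in $B_R$, there is some $b\in\partial$ with $\kappa(b)=\kappa(S)$ such that $\pi(S)$ is $\delta$-close to $[\ast,\pi(b)]$.

Number the vertices of each $\tau\in\mathcal{T}$ so that $(S_1|S_2)_\ast$ is maximal. Then $\dd(\ast,\pi(S_i))\geq(S_1|S_2)_\ast+9L$ for $i=1,2$. Let $b_1,b_2\in\partial$ be associated to $S_1,S_2$, and let $t$ be the integer part of $(b_1|b_2)_\ast$. Then $t=(S_1|S_2)_\ast+O(\delta)$, and the portion of $[\ast,\pi(b_i)]$ between times $t$ and $t+L$ is $O(\delta)$-close to $[\pi(S_1),\pi(S_2)]$. We say that $\tau$ has \emph{type} $(\kappa(S_1),t)$.

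Fix $q$, and set $\partial_q:=\{b\in\partial\mid\dd(\kappa(b),q)\leq M\}$. Let $\nu(t)$ be the largest size of a subset of $\partial_q$ whose pairwise Gromov products at $\ast$ are $\leq t$. We assert that
\begin{equation}\label{eq:Packing}
\#\{\tau\in\mathcal{T}\text{ of type }(q,t)\}\leq N\big(\nu(t+L)-\nu(t-L)\big).
\end{equation}
Let $P$ realise $\nu(t-L)$, and say that $b,b'$ are \emph{close} if $(b|b')_\ast>t+L$. Let $\tau$ have type $(q,t)$. If $b_1,b_2$ were close to $p_1,p_2\in P$ respectively, then $(p_1|p_2)_\ast\geq t-O(\delta)$. This would force $p_1=p_2$, and then $(b_1|b_2)_\ast\geq t+L-O(\delta)$, which is false. So one of $b_1,b_2$, say $b(\tau)$, is close to no point of $P$; note that it is close to itself. If $b(\tau)$ and $b(\tau')$ are close, then $\tau$ and $\tau'$ overlap. We can therefore select a proportion $\geq1/N$ of these tripods whose points $b(\tau)$ are pairwise not close. Adding them to $P$ proves \eqref{eq:Packing}.

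Sum \eqref{eq:Packing} over $t$, and then over $q$. Each $b$ lies in boundedly many $\partial_q$, so
$$\alpha R^d\leq|\mathcal{T}|\leq2LN\sum\nolimits_q|\partial_q|=o(R^d).$$
This contradiction proves Claim~\ref{claim:Tripod}.

\medskip
As a consequence, every finite subset of $\pi(Y)$ lies within $O(L)$ of a geodesic joining two of its points at maximal distance. By a diagonal argument, there is a map $\eta:Y\to\R$ such that $|\eta(S)-\eta(S')|=\dd(\pi(S),\pi(S'))+O(L)$. It remains to show that $Y$ cannot stretch along this line. This is where we use that $e\geq2$.

Assume that $\pi(Y)$ is unbounded with positive probability. Fix $\rho$ much larger than $L$, and $D'$ much larger than $\rho$. Call $S\in Y$ \emph{marked} if it has a partner $S'\in Y$ with $\dd_{K_A}(S,S')\leq M$ and $\dd(\pi(S),\pi(S'))\geq D'$. We choose $M$ so that marked elements exist with positive probability.

A ball of radius $2\rho$ in $Z$ contains the projections of only finitely many marked elements of a given $Y_\sigma$. Otherwise, for infinitely many of them, $\eta(S')-\eta(S)$ would have the same sign. The corresponding geodesics $[\pi(S),\pi(S')]$ would all pass $O(\delta)$-close to two fixed points at distance $D$, contradicting Claim~\ref{claim:Finite}.

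Define the \emph{level} of a marked element $S\in Y_\sigma$ as the set of the elements of $Y_\sigma$ that project within $\rho$ of $\pi(S)$. Let every element of $Y$ that lies in some level select one of the finitely many corresponding marked elements. Within one level, only finitely many selections are possible. So, by mass transport, levels are finite. Choose $N$ such that, with positive probability, some marked element has a level of size $\leq N$, and call such elements \emph{good}. Thanks to $\eta$, we see that only finitely many good elements of $Y_\sigma$ project into any given bounded set.

In each slice that contains a good element, send every element to a good one whose projection is nearest. By mass transport again, $\eta$ is proper on such a slice $Y_\sigma$, and $Y_\sigma$ contains infinitely many good elements.

Let $S,S'\in Y_\sigma$ be good, and let $y$ be the sum of the simplices of $y_\sigma$ that have a vertex in $\eta^{-1}([\eta(S),\eta(S')])$. This is a finite chain, which can be made arbitrarily large. The vertices of $\partial y$ lie in the levels of $S$ and $S'$, so there are at most $2N$ of them. Since $e-1\geq1$, each connected component of $\partial y$ bounds a unique $e$-chain in $K_{q_0}$. Up to the cocompact action of the stabiliser of $q_0$, there are finitely many possible components. So the size of $y$ is bounded, a contradiction.
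\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Reduction}]
Among all the extensions of $f$, choose one with an invariant conjugacy class of proper free factors $[A]$ of maximal rank, allowing $A=\{1\}$. Assume that this rank is at most $n-2$.

The closure of $\pi(Y)$ in the space of projective very small trees is a non-empty compact set, which depends measurably and equivariantly on $\omega$. By Proposition~\ref{prop:Bounded} and Theorem~\ref{thm:Known}(c), it contains no arational tree. Since $\Z^d$ is amenable, these sets carry an equivariant measurable family of probability measures \cite[Chapter~4]{Zim84}. Theorem~\ref{thm:Known}(d) turns it into an equivariant family of probability measures on the countable set of conjugacy classes of relative free factors. An ergodic component of the corresponding skew product is an extension of $f$ with an invariant relative free factor $[A']$.

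If $A'$ contains a conjugate of $A$, this contradicts maximality. Otherwise, $\{[A],[A']\}$ is an invariant free factor system with two components, which contradicts Lemma~\ref{lem:Support}.
\end{proof}

\subsection{Proofs of the main theorems}\label{section:End}

\begin{lemma}\label{lem:Corank}
If $\Out(\F_n)$ contains a non-degenerate $d$-flat, then $\erk(\Aut(\F_{n-1}))\geq d-1$.
\end{lemma}

\begin{proof}
Write $F=A\ast\langle t\rangle$, and let $\beta_0$ be the Bass--Serre tree of this HNN extension, with an invariant orientation. Its stabiliser $H\leq\Out(F)$ consists of the classes with a representative that preserves $A$ and sends $t$ into $At$. This representative is unique, so $H$ is an extension of $\Aut(A)$ with kernel $A$. By Theorem~\ref{thm:Ext}, it suffices to find a non-degenerate $d$-flat in $H$.

We use the retraction of Handel and Mosher \cite{HM13}. Let $\beta$ be a translate of $\beta_0$. Let $\xi$ assign $F$-equivariantly, to each edge of $\beta$ with either orientation, a point in the boundary of the stabiliser of its terminal vertex. Given a vertex $S\in K$, replace each vertex of $\beta$ with the minimal subtree of its stabiliser in $S$, and attach each outgoing edge at the projection to this subtree of the point given by $\xi$. This produces a tree $r_\xi(S)\in K$. Collapses preserve minimal subtrees and projections, so $r_\xi$ is simplicial. It is a retraction onto the subcomplex $K^\beta$ of such blow-ups of $\beta$. In particular, $K^\beta$ is connected. The stabiliser of $\beta$ acts on it properly and cocompactly, and $r_{g\xi}(gS)=g\,r_\xi(S)$ for every $g\in\Out(F)$.

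Let $f$ be our flat. The pairs $(\beta,\xi)$ with a given vertex group form a compact space. So, by Theorem~\ref{thm:Reduction} and amenability, we may assume that $f$ has an invariant pair $(\beta,\xi)$. Fix a vertex $S_1\in K^{\beta_0}$. Choose $c(\omega)\in\Out(F)$ measurably, such that $c(\omega)\beta_0=\beta(\omega)$ and $c(\omega)S_1$ is uniformly close to $r_{\xi(\omega)}(S_0)$ in $K^{\beta(\omega)}$. Then
$$f'_\omega(v):=c(\omega)^{-1}f_\omega(v)c(v\omega)$$
takes values in $H$. It is Lipschitz for a word metric on $H$, because $f_\omega(v)c(v\omega)S_1$ is uniformly close to $r_{\xi(\omega)}(f_\omega(v)S_0)$.

As $|c(jv\omega)|/j\to0$ in probability, $f'$ and $f$ have the same entropy in $\Out(F)$. If $\Sigma$ generates $H$ and $\Sigma'$ is the union of $\Sigma^j$ with a fixed generating set of $\Out(F)$, then $\|\cdot\|_{\ell_{\Sigma'}}\leq(1+o(1))\|\cdot\|_{\ell_\Sigma}$ as $j\to\infty$. By Lemma~\ref{lem:Seminorm}, the entropy of $f'$ in $H$ is at least its entropy in $\Out(F)$, so it is a norm.
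\end{proof}

\begin{lemma}\label{lem:Subgroup}
With $(G,r)$ as in Theorem~\ref{thm:Main}, $G$ contains $\F_2^r\times\Z$ as an undistorted subgroup.
\end{lemma}

\begin{proof}
This example is classical; see \cite{BW}. Let $a_1,\dots,a_n$ be a basis. The automorphism $\tau:a_2\mapsto a_2a_1$ fixes $B:=\langle a_1,a_2a_1a_2^{-1}\rangle\cong\F_2$ pointwise. Together with the automorphisms $a_i\mapsto ua_iv$, for $i\geq3$ and $u,v\in B$, it generates a subgroup $B^{2n-4}\times\langle\tau\rangle$ of $\Out(\F_n)$.

This subgroup stabilises the free splitting with vertex group $\langle a_1,a_2\rangle$ and $n-2$ loops, whose stabiliser is undistorted \cite{HM13}. Each of the $2n-4$ half-edges gives a morphism from a finite-index subgroup of this stabiliser to $\Aut(\F_2)$. On our subgroup, these morphisms are the projections onto $B\times\langle\tau\rangle$. The latter has finite index in the stabiliser of a curve on the twice-punctured torus, so it is undistorted in $\Aut(\F_2)$ \cite{MM00}. This settles the case of $\Out(\F_n)$.

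In $\Aut(\F_n)$, add the conjugations by $B$. The morphism $\Aut(\F_n)\to\Out(\F_{n+1})$ embeds the resulting group $B^{2n-3}\times\langle\tau\rangle$ into $B^{2n-2}\times\langle\tau\rangle$, sending the new factor diagonally. So it is undistorted as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Rank}]
The lower bounds follow from Lemma~\ref{lem:Subgroup} and Proposition~\ref{prop:Trees}. For the upper bounds, assume that $\erk(\Aut(\F_{n-1}))\leq2n-5$, which is true for $n=3$ by Proposition~\ref{prop:Base}. By Lemma~\ref{lem:Corank}, $\Out(\F_n)$ has no non-degenerate flat of dimension $2n-3$. So $\erk(\Out(\F_n))\leq2n-4$ by Lemma~\ref{lem:Seminorm}. Theorem~\ref{thm:Ext} then gives $\erk(\Aut(\F_n))\leq2n-3$, which completes the induction.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:Main} and~\ref{thm:Gentle}]
Theorem~\ref{thm:Gentle} follows from Theorem~\ref{thm:Rank} and Proposition~\ref{prop:Trees}. In Theorem~\ref{thm:Main}, the implication $(v)\Rightarrow(i)$ is given by Lemma~\ref{lem:Subgroup}. Clearly, $(i)$ implies $(ii)$ and $(iii)$, each of which implies $(iv)$. Finally, assume $(iv)$. Theorem~\ref{thm:Gentle} gives $k\leq r$. Since $\Z^{k+m}$ embeds coarsely into $G$, the integer $k+m$ is at most the rational cohomological dimension of $G$ \cite{Sau06}, which is $r+1$ \cite{CV86}.
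\end{proof}

\end{document}
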